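\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{question}[equation]{Question}

\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\len}{length}
\newcommand{\kk}{\Bbbk}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\NN}{\mathbb N}
\newcommand{\KK}{\mathbb K}
\newcommand{\sT}{\mathcal T}
\newcommand{\sW}{\mathcal W}
\newcommand{\sO}{\mathcal O}
\newcommand{\sM}{\mathcal M}
\newcommand{\hL}{\widehat\Lambda}
\newcommand{\eps}{\varepsilon}

\title{Finitely generated subalgebras of the Weyl algebra are noetherian}
\author{Claude}
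\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, in characteristic zero, every finitely generated subalgebra of the first Weyl algebra is noetherian. The same holds for every finitely generated subalgebra of quadratic growth in any of the non-PI division rings on Artin's conjectural list of noncommutative surfaces. We also determine which of these algebras are supernoetherian. They include the invariants of the Weyl algebra under any noncyclic finite subgroup of $SL_2$.
\end{abstract}
\maketitle

\section{Introduction}\label{INTRO}

Fix an algebraically closed field $\kk$ of characteristic zero. Algebras are taken over $\kk$, and noetherian means left and right noetherian. By Hilbert's basis theorem a finitely generated commutative algebra is noetherian. For noncommutative algebras this fails badly, even among subalgebras of very well-behaved rings. The purpose of this paper is to prove that it remains true for a large class of noncommutative affine surfaces.

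We first describe the class. Artin has conjectured \cite{Ar} (see also \cite{SV}) that the function skew field of a noncommutative surface is either finite over its centre or is the quotient division ring $D$ of a ring $\Lambda$ of one of three types. Here $K$ is the function field of a smooth projective curve $C$.
\begin{enumerate}
\item[(I)] $\Lambda=K[\partial]$, the ring of differential operators defined by a nonzero derivation $\partial$ of $K$.
\item[(II)] $\Lambda=K[t^{\pm1};\sigma]$, where $|\sigma|=\infty$ and either $C$ is elliptic, or $K=\kk(x)$ and $\sigma(x)=qx$.
\item[(III)] $\Lambda=S[g^{-1}]_0$, where $S$ is a $3$-dimensional Sklyanin algebra that is not finite over its centre and $g\in S_3$ is its central element.
\end{enumerate}
(The automorphism $x\mapsto x+1$ is omitted from (II) because it gives the Weyl skew field, which occurs in (I).) The letters $\Lambda$ and $D$ keep this meaning throughout. We call a subalgebra $R\subseteq D$ \emph{admissible} if it is generated by a finite dimensional subspace $V\ni1$ with $\dim V^n=O(n^2)$.

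\begin{theorem}\label{mainthm}
{\rm (1)} Every finitely generated subalgebra of the Weyl algebra $A_1(\kk)$ is noetherian and finitely presented.

{\rm (2)} More generally, let $D$ be of type {\rm (I)}, {\rm (II)} or {\rm (III)}. Then every admissible subalgebra $R$ of $D$ is noetherian and finitely presented. If $R$ is noncommutative, it has an $\NN$-filtration whose associated graded ring is connected graded and noetherian.
\end{theorem}

Rogalski, Sierra and Stafford \cite[Question~3.1]{RSS} asked whether $A_1(\kk)$, or the Jordan plane inside it, has a finitely generated non-noetherian subalgebra. By part (1), neither does. Part (2) also applies to all finitely generated subalgebras of rings of differential operators on affine curves and, when $q$ is not a root of unity, of the quantum torus and the quantum Weyl algebra. The hypotheses on growth and on the characteristic are both needed; see Section~\ref{QUESTIONS}.

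There are three closely related earlier results. Artin and Stafford \cite[Theorem~0.4]{AS} proved that a finitely generated, connected \emph{graded} non-PI domain of Gelfand--Kirillov dimension two is noetherian, and Theorem~\ref{mainthm} is an ungraded counterpart of this. Bell \cite{Be2} proved that a finitely generated \emph{simple} domain of quadratic growth is noetherian. Finally, it is shown in \cite{RSS} that the ring $\Lambda$ of type (III), and the twisted homogeneous coordinate rings of elliptic curves with $|\sigma|=\infty$, are \emph{supernoetherian}: all of their subalgebras are finitely generated and noetherian. In Theorem~\ref{thm:super} we determine which admissible algebras have that property. This has the following consequence.

\begin{theorem}\label{superthm}
{\rm (1)} If $D$ is of type {\rm (III)}, or of type {\rm (II)} with $C$ elliptic, then every admissible subalgebra of $D$ is supernoetherian.

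{\rm (2)} Let $H$ be a finite subgroup of $SL_2(\kk)$. Then $A_1(\kk)^H$ is supernoetherian if and only if $H$ is not cyclic.
\end{theorem}

The argument of \cite{RSS} uses one filtration for all subalgebras. That cannot work in $A_1(\kk)$, so we construct a filtration adapted to $R$ from finitely many valuations of $D$. Several ingredients have known models. Our family of valuations is an analogue of the valuative tree \cite{FJ}, and the filtration imitates the description of integral closures by Rees valuations \cite{Re}. The study of poles along an orbit is in the spirit of \cite{AS}. The choice of lattices in Proposition~\ref{prop:nopoles} is modelled on the tidy subgroups of \cite{Wi}.

Section~\ref{GRADED} treats graded algebras and Section~\ref{DEGREE} introduces the valuations. Section~\ref{POLES} shows that they detect enough poles. The two theorems are proved in Sections~\ref{RESULT} and~\ref{SUPER}, and we end with some examples and questions.

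\section{Graded algebras}\label{GRADED}

Let $X$ be a smooth projective curve and let $\tau$ be an automorphism of $\kk(X)$ of infinite order, acting on points so that $\ord_{\tau P}\tau(f)=\ord_Pf$. Then $\tau$ fixes at most two points, and none if $X$ is elliptic. All other points have infinite orbits, and we call them \emph{moving}. For a divisor $\Delta>0$ put $\Delta_j=\Delta+\tau\Delta+\dots+\tau^{j-1}\Delta$, and form the twisted homogeneous coordinate ring
\[B=\bigoplus_{j\geq0}H^0(\Delta_j)t^j\ \subseteq\ \kk(X)[t;\tau].\]
A nonzero element $a=ft^e$ of $B$ has the divisor of zeros $Z(a)=\operatorname{div}f+\Delta_e$.

\begin{lemma}\label{lem:bimodule}
Let $a,c\in B$ be nonzero homogeneous elements of positive degree, and suppose that $Z(a)$ consists of moving points. Then $cB+Ba$ and $aB+Bc$ have finite codimension in $B$. Every graded subalgebra $G\subseteq B$ that contains $a$ is noetherian.
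\end{lemma}

\begin{proof}
Let $d=\deg c$ and $e=\deg a$. Then
\[cB_{j-d}=H^0(\Delta_j-Z(c))t^j\qquad\text{and}\qquad B_{j-e}a=H^0(\Delta_j-\tau^{j-e}Z(a))t^j.\]
For $j\gg0$ the divisors $Z(c)$ and $\tau^{j-e}Z(a)$ are disjoint and $H^1(\Delta_j-Z(c)-\tau^{j-e}Z(a))=0$. Hence these two spaces span $B_j$. The same argument applies to $aB+Bc$.

It follows that $B$ is a finitely generated module over a commutative polynomial ring in two variables, acting as left multiplication by $c$ and right multiplication by $a$. Given a nonzero graded right ideal $I$ of $G$, choose $c\in I$. Then $G$ is a submodule of $B$, so it too is finitely generated. Therefore $G/cG$ is a finitely generated right $\kk[a]$-module, and $I$ is finitely generated. The proof for left ideals is symmetric.
\end{proof}

\begin{lemma}\label{lem:window}
Let $G=\bigoplus_{j\geq0}G_jt^j$ be a graded subalgebra of $\kk(X)[t;\tau]$ with $G_0=\kk$ and $t\in G$. Suppose that the poles of the functions in $\bigcup G_j$ have bounded order and lie on finitely many orbits of moving points. Then $G$ is noetherian.
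\end{lemma}

\begin{proof}
If there are no poles then $G=\kk[t]$. Otherwise, consider an orbit $\{P_n=\tau^nP_0\}$ on which poles occur. Label it so that the largest pole order $\mu$ on this orbit is attained at $P_0$, by $f_0\in G_{j_0}$ say. Suppose that $f\in G_j$ has a pole at $P_n$. If $n\geq j$, then
\[ft^j\cdot t^{n-j}\cdot f_0t^{j_0}=f\tau^n(f_0)t^{n+j_0}\]
has a pole of order greater than $\mu$ at $P_n$. If $n\leq-j_0$, then $f_0t^{j_0}\cdot t^{-n-j_0}\cdot ft^j$ has such a pole at $P_0$. Thus $-j_0<n<j$.

Let $\Delta$ be the sum, over these orbits, of the divisors $\mu\sum_{-j_0<n\leq0}P_n$. We have shown that $G_j\subseteq H^0(\Delta_j)$. As $Z(t)=\Delta$, Lemma~\ref{lem:bimodule} applies.
\end{proof}

\section{Degree functions}\label{DEGREE}

A \emph{degree function} on $D$ is a map $w:D\to\QQ\cup\{-\infty\}$ such that $-w$ is a valuation that is trivial on $\kk$. We write $\bar y$ for the leading form of $y$ in $\gr_wD$. We now define a set $\sT$ of degree functions, which is understood to be closed under multiplication by positive rationals.

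First, $\sT$ contains the following \emph{principal} degree functions. In type (I) we take the order $w_\infty$ of an operator. In type (II) we take
\[w_+\Bigl(\sum f_it^i\Bigr)=\max\{i:f_i\neq0\},\qquad w_-\Bigl(\sum f_it^i\Bigr)=-\min\{i:f_i\neq0\}.\]
In type (III), $\Lambda$ has a filtration with $\gr\Lambda=B(E,\sM,\tau)$, where $E$ is elliptic, $\sM$ is ample and $|\tau|=\infty$ \cite[Corollary~2.3]{RSS}. We take the resulting degree function $w_\infty$.

The other members of $\sT$ are attached to \emph{special} places $p$ of $K$. In type (I) every place is special, and in type (II) the special places are those fixed by $\sigma$. Thus in type (III), and in type (II) with $C$ elliptic, there are only the principal degree functions. We call these the \emph{elliptic cases}.

Fix a local parameter $z$ at a special place $p$, with $z=x^{\pm1}$ in type (II). Let $\KK=\bigcup_N\kk((z^{1/N}))$, and write $|f|=-\ord_zf$ for $f\in\KK$. In type (I), put $\theta=z\,d/dz$ and $\hL=\KK[\theta]$. In type (II), extend $\sigma$ to $\KK$ by choosing compatible roots of $q$, and put $\hL=\KK[t^{\pm1};\sigma]$. Then $\Lambda\subseteq\hL$. Define
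\begin{align*}
w_{\gamma,r}\Bigl(\sum f_i(\theta-\gamma)^i\Bigr)&=\max(|f_i|+ir)&&(\gamma\in\KK,\ r\in\QQ_{\geq0})&&\text{in type (I),}\\
w_r\Bigl(\sum f_it^i\Bigr)&=\max(|f_i|+ir)&&(r\in\QQ)&&\text{in type (II).}
\end{align*}
These define ring filtrations of $\hL$. In type (I) the associated graded ring is generated by the $z^\alpha$ and the class $\eta$ of $\theta-\gamma$. These commute if $r>0$, while $\eta z^\alpha=z^\alpha(\eta+\alpha)$ if $r=0$. In type (II) the associated graded ring is a skew Laurent ring in $\eta=\bar t$. All these rings are domains, so we obtain degree functions on $D$. This completes the definition of $\sT$. Note that $w_{\gamma,r}=w_{\gamma',r}$ if $|\gamma-\gamma'|\leq r$.

For each $w\in\sT$ there is a graded embedding
\[\gr_wD\ \subseteq\ \kk(X_w)[s^{\pm1};\sigma_w],\]
where $X_w$ is a smooth projective curve, $\deg s>0$, and $\sigma_w$ is the identity or has infinite order. For principal $w$ this is clear. Otherwise take $\kk(X_w)=\kk(\xi)$ with $\xi=z^r\eta$, and $s=z^{-1/N}$ for suitable $N$. Then $\sigma_w$ is the identity for $w_{\gamma,r}$ with $r>0$, is a nonzero translation for $w_{\gamma,0}$, and multiplies $\xi$ by a non-root of unity for $w_r$. If $P\in X_w$ is fixed by $\sigma_w$, then $\ord_P(fs^j)=\ord_Pf$ is additive on products of homogeneous elements.

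\begin{lemma}\label{lem:directions}
Let $w\in\sT$ and let $P\in X_w$ be fixed by $\sigma_w$. There are $w_\eps\in\sT$, defined for small rational $\eps>0$, such that $w_\eps(y)\to w(y)$ as $\eps\to0$ for all $y\in D^\times$. If $w(y)=0$, then $w_\eps(y)=-\eps\ord_P\bar y$ for all sufficiently small $\eps$.
\end{lemma}

\begin{proof}
For $w=w_{\gamma,r}$ take $w_{\gamma,r+\eps}$ if $P=\infty$, and $w_{\gamma+cz^{-r},r-\eps}$ if $P=c\in\kk$. For $w=w_r$ take $w_{r+\eps}$ if $P=\infty$, and $w_{r-\eps}$ if $P=0$. If $w$ is principal then $P$ is a special place; take $\eps w_{0,1/\eps}$ or $\eps w_{\pm1/\eps}$, and let $s$ be the class of $\theta$ or $t^{\pm1}$. In each case the definitions give $w_\eps(y)=w(y)-\eps\ord_P\bar y$ for $0\neq y\in\Lambda$ and small $\eps$. Both sides are additive on products, so the formula extends to $D^\times$.
\end{proof}

We will use the fact that every nonzero $\lambda\in\hL$ is a product of linear factors. In type (I) this is the classical formal factorisation theorem \cite[Theorem~3.1]{PS}. In type (II) it is also standard, and we recall the argument. Let $\lambda=\sum f_it^i$ have at least two terms. After rescaling $\lambda$ and $t$ by elements of $\KK^\times$, we may assume that all $f_i\in\kk[[z^{1/N}]]$ and that $\chi(T)=\sum f_i(0)T^i$ has at least two terms. Write $\sigma(z^{1/N})=q_Nz^{1/N}$. Rescaling $t$ by a constant, we arrange that $\chi(1)=0$ and $\chi(q_N^j)\neq0$ for $j\geq1$. Then $\sum f_i\sigma^i(h)=0$ can be solved recursively with $h=1+h_1z^{1/N}+\cdots$, and $t-\sigma(h)/h$ is a right factor of $\lambda$.

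In terms of such a factorisation,
\begin{equation}\label{eq:factor}
\begin{split}
w_{\gamma,r}\Bigl(f\prod(\theta-\gamma_i)\Bigr)&=|f|+\sum\max(r,|\gamma-\gamma_i|),\\
w_r\Bigl(ft^m\prod(t-\gamma_i)\Bigr)&=|f|+mr+\sum\max(r,|\gamma_i|).
\end{split}
\end{equation}
The composition factors of $\hL/\lambda\hL$ are the one-dimensional modules $M_{\gamma_i}$, where $M_\gamma$ denotes $\hL/(\theta-\gamma)\hL$ or $\hL/(t-\gamma)\hL$. If $M_\gamma\cong M_{\gamma'}$, then $\gamma-\gamma'=\theta(f)/f$, respectively $\gamma/\gamma'=\sigma(f)/f$, for some $f\in\KK^\times$. Thus the terms of the sums in \eqref{eq:factor} depend only on the isomorphism classes of the $M_{\gamma_i}$.

For a finite dimensional subspace $U\subseteq D$ containing $1$, put $\varphi_U(u)=\max_{v\in U}u(v)\geq0$. The maximum may be taken over a basis. The next result is a maximum principle.

\begin{proposition}\label{prop:max}
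Let $R\subseteq D$ be a finitely generated subalgebra, let $U\subseteq R$ be as above and put $\varphi=\varphi_U$. There is a finite set $\sW\subseteq\sT$ such that, for all $0\neq y\in R$ and $\kappa\geq0$:
\begin{enumerate}
\item if $w(y)\leq\kappa\varphi(w)$ for all $w\in\sW$, then $u(y)\leq\kappa\varphi(u)$ for all $u\in\sT$;
\item if $w(y)<0$ for all $w\in\sW$, then $u(y)<0$ for all $u\in\sT$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put the principal degree functions in $\sW$. This settles the elliptic cases, so assume that $\Lambda$ is of type (I) or (II). Let $V\supseteq U$ be a finite dimensional generating space for $R$. Fix a basis of $V$ containing a basis of $U$, and write its elements as $v=b_vb^{-1}$ with $b,b_v\in\Lambda$.

We first dispose of almost all places in type (I). Choose $b$ monic. For almost all $p$, the derivation $\partial$ is a unit multiple of $d/dz$, and $b$ and the $b_v$ lie in $A=\sO_{C,p}[\partial]$ and have unit leading coefficients. Then $VA/A$ is a finitely generated right $\sO_{C,p}$-module. So is $V^nA/A$, because $V^{j+1}A/V^jA$ is a finite sum of homomorphic images of $VA/A$. Hence for each $y\in R$ there is a monic $b_y\in A$ with $yb_y\in A$. Any $u=w_{\gamma,r}$ at $p$ has $u(\partial)\geq1$. Therefore $u(\lambda)\leq u(\partial)w_\infty(\lambda)$ for $\lambda\in A$, with equality if the leading coefficient is a unit. It follows that $u(y)\leq u(\partial)w_\infty(y)$ and $\varphi(u)=u(\partial)\varphi(w_\infty)$. So (1) and (2) hold for these $u$.

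Only finitely many special places remain; fix one. For $y\in V^n$, the right ideal $\{\lambda\in\Lambda:y\lambda\in\Lambda\}$ is principal, say equal to $b_y\Lambda$, and $\Lambda/b_y\Lambda$ embeds in $V^n\Lambda/\Lambda$. As above, the composition factors of this module are among those of $V\Lambda/\Lambda$. Tensoring with $\KK$, we find a nonempty finite set $\Gamma\subseteq\KK$, independent of $y$, such that every composition factor of $\hL/b_y\hL$ is isomorphic to $M_{\gamma'}$ for some $\gamma'\in\Gamma$. Enlarge $\Gamma$ so that the same holds for $b$ and the $b_v$.

Consider type (I). By \eqref{eq:factor},
\begin{equation}\label{eq:potential}
w_{\gamma,r}(y)=c+\sum_i\max(r,|\gamma-\gamma_i|)-\sum_j\max(r,|\gamma-\gamma'_j|),
\end{equation}
where $c$ is a constant, $\gamma_i\in\KK$ and $\gamma'_j\in\Gamma$. If $y$ is one of the basis elements, we may also take $\gamma_i\in\Gamma$. Given $(\gamma,r)$, choose $\gamma_0\in\Gamma$ with $|\gamma-\gamma_0|$ minimal and put $r_0=\max(r,|\gamma-\gamma_0|)$. The ultrametric inequality gives
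\[\max(r,|\gamma-\gamma'|)\leq\max(r_0,|\gamma_0-\gamma'|)\qquad\text{for all }\gamma'\in\KK,\]
with equality when $\gamma'\in\Gamma$. Hence $w_{\gamma,r}(y)\leq w_{\gamma_0,r_0}(y)$ and $\varphi(w_{\gamma,r})=\varphi(w_{\gamma_0,r_0})$. So we need only consider the finitely many rays $r\mapsto w_{\gamma_0,r}$ with $\gamma_0\in\Gamma$.

Subdivide each ray at finitely many rational points, including $r=0$, so that $\varphi$ and the functions $\max(r,|\gamma_0-\gamma'|)$ for $\gamma'\in\Gamma$ are affine on each piece. Add the points of subdivision to $\sW$. By \eqref{eq:potential}, the function $w_{\gamma_0,r}(y)-\kappa\varphi(w_{\gamma_0,r})$ is convex on each piece. Its slope for $r\gg0$ is $w_\infty(y)-\kappa\varphi(w_\infty)\leq0$. It therefore attains its maximum at a point of subdivision. This proves (1) and, on taking $\kappa=0$, also (2).

In type (II) the argument of the last paragraph applies directly to the line $r\mapsto w_r$, with $w_+$ and $w_-$ controlling the slopes at its two ends.
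\end{proof}

The growth hypothesis controls the poles of leading forms at moving points.

\begin{lemma}\label{lem:poles}
Let $R$ be admissible and let $w\in\sT$ have $|\sigma_w|=\infty$.

{\rm (1)} Let $0\neq a\in R$ with $w(a)\neq0$, and let $\tau$ be conjugation by $\bar a$ on $\kk(X_w)$. Consider the functions $\bar y\bar a^{-j}$, where $y\in R$, $j\in\ZZ$ and $w(y)=jw(a)$. Their poles at moving points have bounded order and lie on finitely many $\tau$-orbits.

{\rm (2)} If $R$ is noncommutative and $y\in R$ has $w(y)=0$, then $\bar y$ has no pole at a moving point.
\end{lemma}

\begin{proof}
(1) Suppose not. Then we can choose such functions $f_l=\bar y_l\bar a^{-j_l}$, for $l\geq1$, so that on some infinite orbit $f_l$ has a pole of greater order than any that $f_1,\dots,f_{l-1}$ have there. Let $\mu_l$ be the largest order of a pole of $f_l$ on that orbit. A nontrivial linear combination of the $\tau^i(f_l)$, for fixed $l$, again has a pole of order $\mu_l$ on the orbit, as one sees by looking at the last point where this order occurs. So all the functions $\tau^i(f_l)$ are linearly independent.

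The leading form of $a^iy_la^{i'}$ is $\tau^i(f_l)\bar a^{\,i+i'+j_l}$. Hence the elements $a^iy_la^{i'}$ are linearly independent as well. If $a\in V^d$, then for every $m$ there is a constant $c$ with $\dim V^{dn+c}\geq mn^2/2$ for all $n$. This contradicts admissibility.

(2) An element $a$ as in (1) exists, since otherwise $R$ would embed in $\kk(X_w)$. Now apply (1) to the powers of $y$.
\end{proof}

\section{Elements without poles}\label{POLES}

In this section we show that a noncommutative admissible algebra contains no nonzero element whose degree is negative throughout $\sT$. Modules are right $\Lambda$-modules, and a \emph{torsion module} is always finitely generated.

Choose $\zeta\in K\smallsetminus\kk$ in types (I) and (II), and $\zeta\in\Lambda\smallsetminus\kk$ in type (III). Let $\rho(N)$ be the rank of a module $N$ over $\kk[\zeta]$. We need three facts.
\begin{enumerate}
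\item[(a)] If $N\neq0$ is torsion then $0<\rho(N)<\infty$. Hence $\len N\leq\rho(N)$.
\item[(b)] For $0\neq\lambda\in\Lambda$ we have $\rho(\Lambda/\lambda\Lambda)=\iota(\lambda)$, where $\iota$ is a positive multiple of $w_\infty$ or of $w_++w_-$.
\item[(c)] If $N$ and $N'$ are torsion then $\dim_\kk\Hom(N,N')<\infty$. Hence $\End M=\kk$ for a simple module $M$.
\end{enumerate}
In types (I) and (II) the torsion modules are those of finite dimension over $K$. Then (a) and (b) are clear, and (c) holds because the field of constants of $K$ is $\kk$.

In type (III), put $B=\gr\Lambda$. Write $N$ as a factor of a finite sum of modules $\Lambda/c\Lambda$ with $c\neq0$, and give it the induced filtration. By Lemma~\ref{lem:bimodule}, every nonzero homogeneous element of $B$ acts surjectively on $\gr N$ in large degree. Comparing dimensions, we get:
\begin{equation}\label{eq:bijective}
\text{for $0\neq\lambda\in\Lambda$, the element $\bar\lambda$ acts bijectively on $\gr N$ in large degree.}
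\end{equation}
So $N$ is finitely generated over $\kk[\zeta]$, and each $\lambda\neq0$ has finite dimensional kernel on $N$, which gives (c). As $\Lambda$ is simple \cite[Theorem~I]{ATV}, it has no nonzero finite dimensional modules, which gives (a). Finally, (b) holds since $B/\bar\lambda B$ has dimension $w_\infty(\lambda)\deg\sM$ in every large degree.

A \emph{lattice} is a nonzero finitely generated submodule of $D$. For lattices $L,L'$ put
\[[L:L']=\rho\bigl(L/(L\cap L')\bigr)-\rho\bigl(L'/(L\cap L')\bigr).\]
This index is additive and invariant under left multiplication by $D^\times$. So (b) gives $[L:yL]=\iota(y)$ for all $y\in D^\times$.

\begin{lemma}\label{lem:linear}
Let $R=\kk\langle V\rangle$ be noncommutative and admissible, with $1\in V$. Then $\rho(V^nL/L)=O(n)$ for every lattice $L$.
\end{lemma}

\begin{proof}
Put $F=\kk(\zeta)$. By (a) there is a finite set $Y\subseteq D^\times$ with $VL\subseteq LF+YF$. By induction $V^nL\subseteq LF+V^{n-1}YF$. It therefore suffices to show that $d_n=\dim_FV^nyF$ is $O(n)$ for each $y\in D^\times$.

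We use a theorem of Bell \cite[Theorem~1.4]{Be1}: the quotient ring of a finitely generated domain of Gelfand--Kirillov dimension less than $3$ is finite dimensional, on the left, over any noncommutative division subalgebra. It applies to $D$ and the quotient ring of the Ore domain $R$. Hence $\sum c_j(y\zeta y^{-1})^j=0$ for some $c_j\in R$, not all zero; say $c_j\in V^d$. Let the domain $R\otimes_\kk F$ act on $D$ by left and right multiplication. Then $y$ is killed by the nonzero element $\sum c_j\otimes\zeta^j$, and so $d_n\leq\dim V^n-\dim V^{n-d}$ for $n\geq d$. As $d_n$ is nondecreasing,
\[nd_n\leq d_{n+1}+\dots+d_{2n}\leq d\dim V^{2n}=O(n^2).\qedhere\]
\end{proof}

\begin{lemma}\label{lem:chains}
Let $M$ be a torsion module, and let $b,b'\in\Lambda$ be nonzero with $u(b')<u(b)$ for all $u\in\sT$. There is a finite dimensional subspace of $M$ that contains every finite sequence $0=m_0,m_1,\dots,m_n$ satisfying $m_{i+1}b=m_ib'$.
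\end{lemma}

\begin{proof}
In type (III), \eqref{eq:bijective} shows that $\deg m_{i+1}\leq\max(n_0,\deg m_i)$ for a constant $n_0$, and the result follows.

In the other types, fix a $K$-basis of $M$ and let $|m|_p$ be the maximum of $-\ord_p$ over the coordinates of $m$. It suffices to find upper bounds for the $|m_i|_p$ that are independent of the sequence and are zero for almost all $p$.

Let $p$ be special. Identify the module $M_\gamma$ with $\KK$. In type (I), $\eta=\theta-\gamma$ acts on it as $-\theta$, and we put $w=w_{\gamma,0}$. In type (II), $\eta=t\gamma^{-1}$ acts as $\sigma^{-1}$, and we put $w=w_{|\gamma|}$. If $\lambda=\sum\eta^if_i\neq0$, then $w(\lambda)=\max|f_i|$ and
\[|f\cdot\lambda|\leq|f|+w(\lambda)\qquad\text{for }f\in M_\gamma.\]
Put $\alpha=|f|$. Equality holds unless a certain nonzero polynomial in $\alpha$, respectively in $q^\alpha$, vanishes. So it holds whenever $|f|$ is large. Since $w(b')<w(b)$, any sequence in $M_\gamma$ that starts at $0$ and has $|f_{i+1}\cdot b-f_i\cdot b'|$ bounded by a given constant therefore has $|f_i|$ uniformly bounded. Now $M\otimes_K\KK$ has a composition series with factors of the form $M_\gamma$. Choose a basis adapted to this series. Then $b$ and $b'$ act triangularly, and the off-diagonal entries increase $|\cdot|$ by a bounded amount. Induction along the series bounds all the coordinates of the $m_i$, and hence bounds $|m_i|_p$.

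In type (I), the following hold for almost all $p$. The derivation $\partial$ is a unit multiple of $d/dz$ and preserves the $\sO_{C,p}$-span of the basis, the coefficients of $b$ and $b'$ are regular, and the leading coefficient of $b$ is a unit. For such $p$, if $|m|_p>0$ then $|mb|_p=|m|_p+w_\infty(b)>0$. By induction $|m_i|_p\leq0$ for all $i$. This completes type (I).

In type (II) it remains to treat the moving places. The action of $t$ on $M$ is semilinear and bijective. So, for one choice of $\pi=\sigma^{\pm1}$, the difference $|mt^{-1}|_p-|m|_{\pi p}$ is bounded independently of $m\neq0$ for each $p$, and vanishes for almost all $p$. Multiply the recursion on the right by the inverse of the top term of $b$. As $w_+(b')<w_+(b)$, this gives
\[m_{i+1}=\sum_{l\geq1}\bigl(m_it^{-l}f_l+m_{i+1}t^{-l}f'_l\bigr)\]
for finitely many fixed $f_l,f'_l\in K$. Put $\mu(p)=\max(0,|m_1|_p,\dots,|m_n|_p)$. Then $\mu(p)\leq c(p)+\max_{l\geq1}\mu(\pi^lp)$, where $c\geq0$ is a function of finite support that does not depend on the sequence. Since $\mu$ also has finite support, $\mu(p)\leq\sum_{l\geq0}c(\pi^lp)$ for moving $p$. Using $w_-$ instead, we get $\mu(p)\leq\sum_{l\geq0}c'(\pi^{-l}p)$ for another such function $c'$. The smaller of these two bounds vanishes for almost all $p$.
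\end{proof}

\begin{proposition}\label{prop:nopoles}
Let $R$ be noncommutative and admissible. Then no nonzero $x\in R$ has $u(x)<0$ for all $u\in\sT$.
\end{proposition}

\begin{proof}
Suppose that $x$ is such an element, and let $V\ni1,x$ be a finite dimensional generating space for $R$. We will show that $\dim V^n=O(n)$. This forces $R$ to be commutative, by the Small--Warfield theorem \cite{SW} and Tsen's theorem, and so gives a contradiction.

Among all pairs of lattices $L'\subseteq L$ with $xL'\subseteq L$, choose one for which $L/L'$ has minimal length. For a module $N$, define $\alpha,\beta:\Hom(L,N)\to\Hom(L',N)$ by $(\alpha\psi)(\ell)=\psi(\ell)$ and $(\beta\psi)(\ell)=\psi(x\ell)$. Put
\[C_m(N)=\{(\psi_1,\dots,\psi_m)\in\Hom(L,N)^m:\ \alpha\psi_1=0,\ \alpha\psi_{i+1}=\beta\psi_i\text{ for }1\leq i<m\}.\]
The functor $C_m$ is left exact. We claim that, for a simple module $M$, the dimension of $C_m(M)$ is bounded independently of $m$.

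Choose $0\neq\ell_0\in L$, and then $0\neq b\in\Lambda$ such that $\ell_0b\in L'$ and $b'=\ell_0^{-1}x\ell_0b\in\Lambda$. Then $u(b')<u(b)$ for all $u\in\sT$. For an element of $C_m(M)$, the elements $m_i=\psi_i(\ell_0)$ satisfy the recursion of Lemma~\ref{lem:chains}. By (c), the map $\psi\mapsto\psi(\ell_0)$ has finite dimensional kernel. So all the $\psi_i$ lie in a finite dimensional subspace $\Psi\subseteq\Hom(L,M)$ that is independent of $m$. To prove the claim it is now enough to show that $\psi_m$ determines $(\psi_1,\dots,\psi_m)$.

Suppose that some nonzero element of $C_m(M)$ has $\psi_m=0$. If $T$ is an indeterminate, then $\alpha-T\beta$ kills $\sum\psi_iT^i\in\Psi[T]$. By Kronecker's classification of matrix pencils \cite[Chapter~XII]{Ga}, there is a subspace $W\subseteq\Psi$ such that $W'=\alpha W+\beta W$ has $\dim W'<\dim W$. Put
\[L_1=\bigcap_{\psi\in W}\ker\psi\qquad\text{and}\qquad L'_1=\bigcap_{\psi\in W'}\ker\psi.\]
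These are lattices with $L_1'\subseteq L_1$ and $xL'_1\subseteq L_1$. Since $\End M=\kk$, the modules $L/L_1$ and $L'/L'_1$ have lengths $\dim W$ and $\dim W'$. Thus $L_1/L'_1$ is shorter than $L/L'$, contrary to our choice. The claim is proved.

Now let $N=V^{n+m}L/V^nL$. Its composition factors are among the finitely many composition factors of $VL/L$. By the claim, left exactness and Lemma~\ref{lem:linear},
\[\dim C_m(N)=O(\len N)=O(n+m).\]
To $y\in V^n$ we associate the maps $\psi_i(\ell)=yx^i\ell+V^nL$. This defines a linear map $V^n\to C_m(N)$. If $y\neq0$ lies in its kernel, then $yx^mL\subseteq V^nL$, and so
\[0\leq[V^nL:yx^mL]=\rho(V^nL/L)+\iota(y)+m\iota(x).\]
The first two terms on the right are bounded above by a constant times $n$, while $\iota(x)<0$. So the map is injective when $m=cn$ for a suitable constant $c$. Hence $\dim V^n=O(n)$.
\end{proof}

\section{The result}\label{RESULT}

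\begin{lemma}\label{lem:proper}
Let $R$ be noncommutative and admissible, and let $\sW$ be as in Proposition~\ref{prop:max}, for any choice of $U$. If $y\in R$ has $w(y)\leq0$ for all $w\in\sW$, then $y\in\kk$.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:max}(1), $u(y)\leq0$ for all $u\in\sT$. Suppose that $w\in\sW$ has $w(y)=0$. The function $\bar y$ on $X_w$ has no pole at a fixed point, by Lemma~\ref{lem:directions}, and none at a moving point, by Lemma~\ref{lem:poles}(2). So it is constant. Thus for every $w\in\sW$ there is $c_w\in\kk$ with $w(y-c_w)<0$. The element $x=\prod_w(y-c_w)$ has $w(x)<0$ for all $w\in\sW$. By Propositions~\ref{prop:max}(2) and~\ref{prop:nopoles}, $x=0$. Hence $y\in\kk$.
\end{proof}

\begin{proposition}\label{prop:filtration}
Let $R$ be noncommutative and admissible, and let $U\ni1$ be a finite dimensional subspace of $R$. Assume that $u(y)\leq0$ for all $y\in R$ whenever $u\in\sT$ has $\varphi_U(u)=0$. Then every subalgebra $R'$ with $U\subseteq R'\subseteq R$ has an $\NN$-filtration for which $\gr R'$ is connected graded and noetherian.
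\end{proposition}

\begin{proof}
Put $\varphi=\varphi_U$, take $\sW$ from Proposition~\ref{prop:max}, and let $\sW^+=\{w\in\sW:\varphi(w)>0\}$. This set is nonempty by Lemma~\ref{lem:proper}. Rescale its members so that $\varphi(w)=1$, and define
\[\delta(y)=\max_{w\in\sW^+}w(y).\]
If $\delta(y)\leq0$, then $y\in\kk$, by the hypothesis and Lemma~\ref{lem:proper}. The values of $\delta$ have bounded denominators. So, after reindexing, $\delta$ defines an $\NN$-filtration of $R'$ with $\gr R'$ connected. Moreover, Proposition~\ref{prop:max}(1) gives
\begin{equation}\label{eq:bound}
u(y)\leq\delta(y)\varphi(u)\qquad\text{for all }0\neq y\in R\text{ and }u\in\sT.
\end{equation}

There is an injective homomorphism $\gr R'\to\prod_{w\in\sW^+}\gr_wD$. Let $G_w$ be the image of $\gr R'$ in $\gr_wD$. It is spanned by the leading forms of those $y\in R'$ with $w(y)=\delta(y)$. A subdirect product of finitely many noetherian rings is noetherian, so it suffices to prove that each $G_w$ is noetherian.

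Fix $w\in\sW^+$, and let $s$ have degree $1/N$. Let $\overline U\neq0$ be the space spanned by the leading forms of the $v\in U$ with $w(v)=1$. Then $\overline U\subseteq G_w$. We claim that, if $w(y)=\delta(y)=j/N$ and $P\in X_w$ is fixed by $\sigma_w$, then
\begin{equation}\label{eq:integral}
N\ord_P\bar y\ \geq\ j\min_{0\neq\bar v\in\overline U}\ord_P\bar v.
\end{equation}
We may assume that $j>0$. Suppose that the claim fails, and let $v$ run over a basis of $U$. Either $w(y^Nv^{-j})>0$, or this degree is zero and the leading form has a pole at $P$. By Lemma~\ref{lem:directions}, $w_\eps(y^Nv^{-j})>0$ for every such $v$ when $\eps$ is small. Thus $Nw_\eps(y)>j\varphi(w_\eps)$, which contradicts \eqref{eq:bound}.

Suppose first that $\sigma_w$ is the identity. Let $\Delta$ be the smallest divisor with $\overline U\subseteq H^0(\Delta)s^N$. Every point is fixed, so \eqref{eq:integral} gives
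\[\kk[\overline U]\ \subseteq\ G_w\ \subseteq\ \bigoplus_{j\geq0}H^0(\lfloor j\Delta/N\rfloor)s^j.\]
Since $\overline U$ generates $\sO(\Delta)$, the right hand side is a finitely generated $\kk[\overline U]$-module. Hence $G_w$ is noetherian.

Suppose instead that $|\sigma_w|=\infty$. There are at most two fixed points, so we can choose $a\in U$ with $w(a)=1$ such that $\bar a$ attains the minimum in \eqref{eq:integral} at each of them. Let $G'=\bigoplus_{j\geq0}G'_j\bar a^j$ be the subring of $G_w$ spanned by the elements of integral degree. By \eqref{eq:integral}, the functions in $G'_j$ are regular at the fixed points. By Lemma~\ref{lem:poles}(1), their poles have bounded order and lie on finitely many orbits. So $G'$ is noetherian by Lemma~\ref{lem:window}, applied with $t=\bar a$. Finally, sort the degrees of $G_w$ by their classes in $\frac1N\ZZ/\ZZ$. Each of the resulting summands embeds in $G'$, as a right or as a left $G'$-module, on multiplying by a suitable homogeneous element. Thus $G_w$ is a finitely generated $G'$-module on both sides, and is noetherian.
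\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainthm}]
For (2) we may assume that $R$ is noncommutative. Let $U\ni1$ be a finite dimensional generating space. If $\varphi_U(u)=0$, then $u\leq0$ on all of $R$, so Proposition~\ref{prop:filtration} applies with $R'=R$. A connected graded noetherian algebra is finitely presented, and both properties lift from $\gr R$ to $R$. Part (1) follows, since every finitely generated subalgebra of $A_1(\kk)\subseteq\kk(x)[\partial]$ is admissible.
\end{proof}

By faithful flatness, finitely generated subalgebras of the Weyl algebra are then noetherian over an arbitrary field of characteristic zero.

\section{Supernoetherian algebras}\label{SUPER}

For a subalgebra $R\subseteq D$ and $u\in\sT$, put $R_u=\{y\in R:u(y)\leq0\}$. We will use the observation \cite[Section~3]{RSS} that every proper factor of a supernoetherian domain is finite dimensional.

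\begin{theorem}\label{thm:super}
A noncommutative admissible algebra $R$ is supernoetherian if and only if, for each $u\in\sT$, the subalgebra $R_u$ is commutative or equal to $R$. In the elliptic cases this condition always holds.
\end{theorem}

\begin{proof}
Assume the condition, and let $R'\subseteq R$ be a subalgebra. If $R'$ is noncommutative, let $U$ be spanned by $1$ and two noncommuting elements of $R'$. Whenever $\varphi_U(u)=0$, the ring $R_u$ is noncommutative and so equals $R$. By Proposition~\ref{prop:filtration}, $R'$ is finitely generated and noetherian.

Suppose that $R'$ is commutative. As $D$ is not finite over its centre, the fraction field of $R'$ has transcendence degree at most one \cite[Theorem~1.4]{Be1}. So every nontrivial $\kk$-valuation on it has residue field $\kk$. Restrict to $R'$ the filtration of $R$ used in the proof of Theorem~\ref{mainthm}. The image of $\gr R'$ in each $\gr_wD$ is then a connected graded domain whose components have dimension at most one. Such a ring is $\kk$ or is a finite module over a polynomial ring in one variable. So $\gr R'$ is noetherian, and again $R'$ is finitely generated and noetherian.

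Next consider an elliptic case, and suppose that $\kk\neq R_w\neq R$. All points of $X_w$ are moving, so the degree zero part of $\gr_wR$ is $\kk$, by Lemma~\ref{lem:poles}(2). Therefore $R$ has nonzero elements of both positive and negative degree, and these degrees form a group. It follows that every component of $\gr_wR$ has dimension at most one, and that the quotient ring of $R$ has residue field $\kk$. Each element of that ring is then a $w$-adic limit of Laurent polynomials in one fixed uniformiser. This makes $R$ commutative, a contradiction.

Finally, suppose that we are not in an elliptic case and that some $R_u$ is noncommutative. Let $U\subseteq R_u$ be spanned by $1$ and two noncommuting elements, and put $R'=\kk\langle U\rangle$. Then $\varphi_U$ vanishes at $u$, but it is not identically zero, by Lemma~\ref{lem:proper} applied to $R'$. Up to scalars, $\sT$ is the union of the arcs $\{w_{\gamma,r}\}_r\cup\{w_\infty\}$, or of the arcs $\{w_r\}_r\cup\{w_\pm\}$. These arcs all meet, their germs are the families of Lemma~\ref{lem:directions}, and $\varphi_U$ is piecewise linear along them with rational break points. So there are $w\in\sT$ and a family $w_\eps$ with $\varphi_U(w)=0$ and $\varphi_U(w_\eps)>0$ for small $\eps$. Some $v\in U$ then has $w(v)=0$ and $\bar v\notin\kk$. The residue homomorphism $R'\to\kk(X_w)$ thus has infinite dimensional image. Its kernel is nonzero since $R'$ is noncommutative. Hence $R'$, and therefore $R$, is not supernoetherian.
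\end{proof}

For $y\in A_1(\kk)=\kk\langle x,\partial\rangle$, the \emph{symbol} of $y$ will mean its leading form for the filtration with $\deg x=\deg\partial=1$. It is a binary form.

\begin{lemma}\label{lem:stable}
Suppose that the symbol of $y\in A_1(\kk)$ has degree $n>0$ and that all its linear factors have multiplicity at most $m<n/2$. Then $u(y)>0$ for all $u\in\sT$.
\end{lemma}

\begin{proof}
Up to a scalar the symbol is $x^e\prod_{i=1}^{n-e}(\partial-c_ix)$, where $e\leq m$. So $y$ has order $d\geq n-e>0$, and its leading coefficient $f\in\kk[x]$ has degree at most $n-d\leq e$. At a finite place $p$, \eqref{eq:factor} gives
\[w_{\gamma,r}(y)\geq|fz^{-d}|=d-\ord_pf\geq n-2e>0.\]

At the place $\infty$ take $z=x^{-1}$, so that $\theta=-x\partial$. Then $w_{0,2}$ induces the given filtration on $A_1(\kk)$, and \eqref{eq:factor} gives
\[w_{\gamma,r}(y)=n+\sum_{i=1}^d\bigl(\max(r,|\gamma-\gamma_i|)-\max(2,|\gamma_i|)\bigr).\]
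Comparing symbols shows that exactly $n-e$ of the $\gamma_i$ have $|\gamma_i|\leq2$, and that their coefficients of $x^2$ are the $-c_i$.

If $|\gamma|\leq2$, a term of the sum can be negative only when $|\gamma-\gamma_i|<2$. This happens at most $m$ times, and each such term is at least $-2$. So $w_{\gamma,r}(y)\geq n-2m>0$. If $|\gamma|>2$, then $n-e$ terms are at least $|\gamma|-2$. The others, at most $e$ in number, are at least $-|\gamma|$. So $w_{\gamma,r}(y)\geq(n-2e)(|\gamma|-1)>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{superthm}]
(1) For noncommutative algebras this is part of Theorem~\ref{thm:super}. A commutative admissible algebra has Krull dimension at most one, by \cite[Theorem~1.4]{Be1}. Being a finitely generated domain, it is then a finite module over any subalgebra other than $\kk$, and the result follows.

(2) Put $R=A_1(\kk)^H$, which is noncommutative and admissible. If $H$ is cyclic of order $m$, we may assume that it is diagonal. Then $R$ contains $\kk\langle x^m,x\partial\rangle$, which has $\kk[x\partial]$ as a proper factor. So $R$ is not supernoetherian.

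If $H$ is not cyclic, it fixes no line in $\kk^2$. Let $u\in\sT$ and $y\in R_u\smallsetminus\kk$. The symbol of $y$ is $H$-invariant, and by Lemma~\ref{lem:stable} some linear factor accounts for at least half of its degree. So the symbol is a scalar multiple of a power of $\ell\ell'$, where the linear forms $\ell,\ell'$ define an orbit of two lines. Applying this to products shows that the orbit is the same for all such $y$. Thus $\gr R_u\subseteq\kk[\ell\ell']$. The finitely generated subalgebras of $R_u$ therefore have at most linear growth, and are commutative by \cite{SW} and Tsen's theorem. Now apply Theorem~\ref{thm:super}.
\end{proof}

The same criterion applies to the quantum torus $\kk_q[x^{\pm1},t^{\pm1}]$, on which every $u\in\sT$ is given by a nonzero linear form in the exponents.

\begin{corollary}
If $q$ is not a root of unity, the ring $R$ of invariants of $\kk_q[x^{\pm1},t^{\pm1}]$ under $x\mapsto x^{-1}$, $t\mapsto t^{-1}$ is supernoetherian.
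\end{corollary}

\begin{proof}
The support of an element of $R_u$ is symmetric about the origin and lies in a half-plane through the origin. It therefore lies on the boundary line, and so $R_u$ is commutative.
\end{proof}

\section{Questions and Comments}\label{QUESTIONS}

Theorem~\ref{mainthm}(2) fails for cubic growth. In the Weyl skew field put $h=x\partial$, so that $xf(h)=f(h-1)x$, and let $R=\kk\langle x,h^{-1}\rangle$. A word of length $n$ has the form $f(h)x^j$, where $f$ is regular at infinity and has poles of order at most $n$ among the points $0,\dots,n$. So $R$ has at most cubic growth. An element of $h^{-i}xR$ of degree one in $x$ has a pole of order at most $i$ at $h=0$. Hence $h^{-n}x\notin\sum_{i<n}h^{-i}xR$, and $R$ is not noetherian.

Similarly, part (1) fails in characteristic $p>0$, even for the Jordan plane $\kk\langle x,x^2\partial\rangle$. That ring contains $c=(h^p-h)x^{p+1}$ and $a=h^{-1}c^p$. Grade $R=\kk\langle a,c\rangle$ by $\deg c=1$ and $\deg a=p$. Every word of degree $pn+1$ has the form $f(h)c^{pn+1}$, and $a^nc$ is the only one for which $f$ has a pole of order $n$ at $h=0$. So $a^nc\notin\sum_{i<n}a^icR$.

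Our proof depends on knowing the quotient division ring, and we have not been able to answer the following question in general. Theorem~\ref{mainthm} shows that a counterexample would have a quotient ring outside Artin's list.

\begin{question}
Over an algebraically closed field of characteristic zero, is every finitely generated domain of quadratic growth either noetherian or PI?
\end{question}

We used the bound $\dim V^n=O(n^2)$ in Lemmas~\ref{lem:poles} and~\ref{lem:linear}, and we do not know whether it follows from weaker assumptions. Nor do we know whether Theorem~\ref{mainthm}(1) has a converse.

\begin{question}
Is every finitely generated subalgebra of $D$ of Gelfand--Kirillov dimension less than $3$ admissible? Is every noetherian subalgebra of $A_1(\kk)$ finitely generated?
\end{question}

\end{document}
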